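\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Capture of slow solitons]{Capture of slow solitons by an attractive $\delta$--interaction in the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35Q51, 35B40, 37K40.}
\keywords{NLS-$\delta$ equation, soliton capture, Lax pair, Stokes phenomenon}

\begin{abstract}
We consider a slow soliton of the focusing cubic Schr\"odinger equation which approaches an attractive point defect of arbitrary strength $Z$. If its frequency satisfies $\omega>Z^2/4$, we prove that it is captured: the amplitude at the defect stays above a positive constant, independent of the incoming speed, for all later times. If $\omega<Z^2/4$, it is reflected. This dichotomy was observed numerically by Goodman, Holmes and Weinstein. The main step is to show that the collision at zero speed always radiates. The proof uses the Lax pair on each side of the defect and a continuation of the solution to complex time.
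\end{abstract}

\maketitle

\section{Introduction}

The focusing cubic Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+|u|^2u=0,\qquad (x,t)\in\R\time\R,
\end{equation}
has the solitons
$$
e^{i(\omega-v^2)t+ivx}\phi_\omega(x+X-2vt),\qquad \phi_\omega(x)=\sqrt{2\omega}\sech(\sqrt\omega x).
$$
It is completely integrable \cite{ZS}, and its solitons collide elastically. An impurity at the origin is modelled by the NLS-$\delta$ equation
\begin{equation}\label{nlsd}
i\partial_tu+\partial_x^2u+Z\delta(x)u+|u|^2u=0,
\end{equation}
which conserves
$$
M(u)=\frac12\int|u|^2dx,\qquad E(u)=\frac12\int|u_x|^2dx-\frac Z2|u(0)|^2-\frac14\int|u|^4dx.
$$
We shall only consider an attractive defect, $Z>0$. For $\omega>Z^2/4$ it carries the standing wave $e^{i\omega t}\phi_\omega(|x|+x_\omega)$, where $\tanh(\sqrt\omega x_\omega)=Z/(2\sqrt\omega)$. The earlier results closest to ours are the following.
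\begin{enumerate}
\item[$\bullet$] \emph{Standing waves.} They are orbitally stable \cite{GHW}, \cite{FOO}. Angulo and Ponce \cite{AP}, whose paper is our starting point, constructed their periodic counterparts and proved stability for large $\omega$. On the line, asymptotic stability was obtained for small waves in \cite{CuM} and for even perturbations in \cite{DP}; see \cite{MMS} for higher powers. The method of \cite{DP} uses that \eqref{nlsd} is integrable for even data. No such structure is known for general data.
\item[$\bullet$] \emph{Fast solitons.} They split into a transmitted and a reflected part \cite{HMZ}, \cite{DH}. This is proved up to times of order $\log v$.
\item[$\bullet$] \emph{Weak defects.} For small $Z$ the soliton follows a conservative Newton law on a long but finite time interval \cite{HZ}.
\item[$\bullet$] \emph{Slow solitons.} The collision was studied numerically and by collective coordinates in \cite{CM} and \cite{GHW}. Goodman, Holmes and Weinstein \cite{GHW} found that, roughly, a sufficiently slow soliton is trapped if $\omega>Z^2/4$ and reflected if $\omega<Z^2/4$.
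\end{enumerate}

The stability theory describes waves which already sit on the defect. In this paper we ask whether the defect can catch a wave coming from infinity, and we prove the dichotomy of \cite{GHW}. As far as we know, no capture theorem was available for any value of $Z$. Capture requires an irreversible loss of energy, and it is only transient in the finite dimensional model of \cite{GHW}. For small $Z$ one expects the loss to be smaller than every power of $Z$, and for $Z\sim\sqrt\omega$ there is no small parameter.

We therefore do not compute the radiation. If capture fails, a compactness argument gives a solution $U$ which arrives from infinity with zero speed and radiates nothing. We exclude it with the following information.
\begin{enumerate}
\item[$\bullet$] On each half-line \eqref{nlsd} coincides with \eqref{nls} and has Jost solutions. For $U$ they continue analytically across the high part of the continuous spectrum.
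\item[$\bullet$] Near $t=-\infty$ the scattering data of $U$ continue to complex time.
\item[$\bullet$] These two facts force the soliton to return to the side it came from. They also force the incoming and outgoing continuations to agree up to a super-exponentially small error.
\item[$\bullet$] That agreement contradicts the monodromy of the Lax pair around $t=\infty$.
\end{enumerate}

Several ideas are borrowed. The use of the time part of the Lax pair at a boundary is that of Fokas, Its and Sung \cite{FIS}. Our unknown $\mathcal A$ in Subsection 5.2 is the analogue of Simon's $A$-function \cite{Si}. Lemma \ref{cont} is a reflectionless property in the spirit of Remling \cite{Re}. The reduction to a special solution at the threshold energy is in the tradition of \cite{DM}. That a Stokes phenomenon can obstruct non-radiating solutions goes back to Segur and Kruskal \cite{SK}; see \cite{GGSZ} for rigorous results on breathers.

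Our main results are the following.

\begin{teo}\label{main}
Let $Z>0$, $\omega>0$ and $\omega\ne Z^2/4$. There are $v_0,\kappa,C>0$ with the following property. Let $0<v\le v_0$, and let $u$ be a solution of \eqref{nlsd} such that for some $\theta,X\in\R$
\begin{equation}\label{data}
\|u(\cdot,0)-e^{i\theta+ivx}\phi_\omega(\cdot+X)\|_{H^1}+e^{-\sqrt\omega X}\le v^2 .
\end{equation}
\begin{enumerate}
\item If $\omega>Z^2/4$, the soliton is captured: there is $T$ such that
$$|u(0,t)|\ge\kappa\qquad\text{for all } t\ge T.$$
\item If $\omega<Z^2/4$, the soliton is reflected: there are $\theta(t)$ and $X(t)\to+\infty$ such that for all $t\ge0$
$$|u(0,t)|+\|u(\cdot,t)-e^{i\theta(t)}\phi_\omega(\cdot+X(t))\|_{H^1}\le Cv .$$
\end{enumerate}
\end{teo}

Part (1) comes from a statement which involves only the mass and the energy.

\begin{teo}\label{nopass}
Let $Z>0$, $\omega>Z^2/4$ and $\mu>0$. There is $\epsilon>0$ with the following property. Let $u$ be an $H^1$ solution of \eqref{nlsd} with
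$$|M(u)-2\sqrt\omega|+|E(u)+\tfrac23\omega^{3/2}|\le\epsilon .$$
If $|u(0,t_1)|\le\epsilon$ and $|u(0,t_2)|\ge\mu$ for some $t_1<t_2$, then $|u(0,t)|>\epsilon$ for all $t\ge t_2$.
\end{teo}

\noindent{\bf Remarks:}
\begin{enumerate}
\item There is no upper bound on $X$ in \eqref{data}. So Theorem \ref{main} applies to every solution which converges in $H^1$ to a slow soliton as $t\to-\infty$.
\item Since $u$ is bounded in $H^1$, in case (1) a fixed amount of mass stays in $[-1,1]$ forever. We do not claim that the trapped part converges to a standing wave.
\item The constants in case (1) are not effective, and the case $\omega=Z^2/4$ is not treated.
\end{enumerate}

The plan of the paper is as follows. Section 3 concerns the Lax pair on the two half-lines. Section 4 gives the law of motion of a soliton far from the defect. Section 5 shows that the collision at zero speed radiates. The two theorems are proved in Section 6.

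\section{Notation}

We replace $u(x,t)$ by $\sqrt{2\omega}\,e^{i\omega t}u(\sqrt\omega x,\omega t)$. Then \eqref{nlsd} becomes
\begin{equation}\label{eq}
iu_t=(H+1)u-2|u|^2u,\qquad H=-\partial_x^2-2q\delta,\qquad q=\frac Z{2\sqrt\omega}.
\end{equation}
From now on $M=\|u\|^2$ and $E=\|u_x\|^2-\|u\|_{L^4}^4-2q|u(0)|^2$, where $\|\cdot\|$ is the $L^2$ norm. The soliton is $S=\sech$, and the threshold values are $M=2$, $E=-2/3$.

A function on $\R$ is identified with the pair $u_\pm(x)=u(\pm x)$, $x>0$. We put
$$\beta=u(0,t),\qquad\gamma_\pm=\partial_xu_\pm(0,t),\qquad\rho=|\beta|^2 .$$
The sign $\pm$ is omitted in formulas which hold on both sides. The domain $\D$ of $H$ consists of the $u\in H^1(\R)$ with $u_\pm\in H^2$ and
\begin{equation}\label{vertex}
\gamma_++\gamma_-=-2q\beta .
\end{equation}
One has $H\ge-q^2$, and $e^{itH}$ is uniformly bounded on $H^1$ and on $\D$. Equation \eqref{eq} is globally well posed in $H^1$ and preserves $\D$ (\cite{GHW}, \cite{AN}). By local compactness and uniqueness the flow is also weakly continuous in $H^1$. The equation is invariant under the reflection $x\to-x$ and the time reversal $u\to\bar u(x,-t)$.

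Let $w\in C(I;H^1)$ solve $iw_t=(H+1)w+F$, with $F\in L^1(I;H^1)$ and $|I|\le1$. Then the traces $w_\pm'(0)$ exist in $L^2(I)$, satisfy \eqref{vertex}, and
\begin{equation}\label{trace}
\|w'_\pm(0)\|_{L^2(I)}\lesssim\sup_I\|w\|_{H^1(-1,1)}+\|F\|_{L^1(I;L^2(-1,1))}.
\end{equation}
For the even part of $w$ this is \eqref{vertex}. For the odd part, multiply the equation by $\chi(x)\bar w_x$, with a cutoff $\chi$, integrate over $(0,1)\times I$, and argue by density. A bound on a function of $t$ holds \emph{in the mean} if it holds for its $L^2$ norms on unit intervals.

The spectral parameter is $k=\sigma+i\xi$, and we always write
$$\lambda=k^2-1 .$$
A star denotes complex conjugation, with the convention $f^*(k)=\overline{f(\bar k)}$ for functions of $k$. When time is complex, starred quantities are independent unknowns.

\section{The Lax pair on the two half-lines}

\subsection{Jost solutions}
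For $u\in H^1(0,\infty)$ and $\sigma>0$, let $\psi(x,k)=(a,b)$ be the solution of
\begin{equation}\label{laxx}
a_x=\bar ub,\qquad b_x=kb-ua,\qquad\psi(+\infty,k)=(1,0).
\end{equation}
When $x$ is not displayed it is $0$. For $u=S(x-X)$,
\begin{equation}\label{solJ}
\psi(x,k)=\frac1{k+1}\big(k+\tanh(x-X),\,S(x-X)\big).
\end{equation}

\begin{lema}\label{jost}
\begin{enumerate}
\item $\psi$ is holomorphic for $\sigma>0$, $0<|\psi|\le1$, and $|\psi(x,k)|\le e^{\sigma x}|\psi(k)|$. Also $kb(k)\to u(0)$ as $k\to+\infty$, uniformly on bounded sets of $H^1$.
\item On bounded sets of $L^2$ the map $u\mapsto\psi(x,k)$ is Lipschitz, uniformly in $x$ and in $\sigma\ge\sigma_0>0$.
\item If $u\in H^1\cap L^1$, then $\psi$ is continuous up to $i\R$, and $|\psi|=1$ there. On bounded sets of $H^1\cap L^1$, the map $u\mapsto\psi(k)$ is Lipschitz uniformly in $\sigma\ge0$, and $b$ and $kb-u(0)a$ are Lipschitz with values in $L^2(i\R)$.
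\item If $p_j$ are the zeros of $a$, there is a measure $\nu\ge0$ with $2\sum\re p_j+\nu(\R)=\|u\|^2$ and
\begin{equation}\label{riesz}
-\log|a(k)|=\sum_j\log\Big|\frac{k+\bar p_j}{k-p_j}\Big|+\int\frac{\sigma\,d\nu(\eta)}{|k-i\eta|^2}.
\end{equation}
In particular $-\int\log|a(\sigma+i\xi)|\,d\xi\le\pi\|u\|^2$. Moreover $|a(k)|$ is bounded below in terms of $\|u\|$, $\sigma$ and the distance from $k$ to the zeros.
\end{enumerate}
\end{lema}

\begin{proof}
Iterate the equations $a=1-\int_x^\infty\bar ub$ and $b=\int_x^\infty e^{k(x-x')}ua\,dx'$. The term of degree $2j$ of $a$ is bounded by $(\|u\|^2/\sigma)^j/j!$ and by $\|u\|_{L^1}^{2j}/(2j)!$. This gives existence and the uniform Lipschitz bounds. The statements on $|\psi|$ follow from $\partial_x|\psi|^2=2\sigma|b|^2$. An integration by parts gives
$$kb-u(0)a=\int_0^\infty e^{-kx}(u'a+|u|^2b)\,dx ,$$
and hence the limit of $kb$. The bounds in $L^2(i\R)$ follow term by term, from Plancherel's identity in one variable (that of $u'$, when present) and Minkowski's inequality in the others. Finally, \eqref{riesz} is the canonical factorization of the bounded function $a$, and the total mass is found from $k(1-a)\to\|u\|^2$ as $k\to+\infty$.
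\end{proof}

\subsection{Evolution in time}
Let $u$ solve \eqref{eq}, and let $\psi_\pm(k,t)$ be associated with $u_\pm(t)$. On each side
\begin{equation}\label{laxt}
i\psi_t=V\psi,\qquad V=\begin{pmatrix}\rho&-B(k)\\k\beta+\gamma&-\lambda-\rho\end{pmatrix},\qquad B(k)=k\beta^*-\gamma^* .
\end{equation}
Indeed, for data in $\D$ define $V$ at every $x>0$, with $u,u_x$ in place of $\beta,\gamma$. By \eqref{eq}, $i\psi_t-V\psi$ solves the differential equations in \eqref{laxx}. It vanishes at infinity, so it is zero. For $H^1$ data we pass to the limit using \eqref{trace}.

The Weyl function $m=b/a$ therefore satisfies
\begin{equation}\label{ric}
im_t=-\lambda m+k\beta+\gamma-2\rho m+Bm^2,\qquad i\partial_t\log a=\rho-Bm .
\end{equation}
The adjoint of $V(-\bar k)$ is $V(k)$. So if $\chi$ solves \eqref{laxt} with parameter $-k$, then $\chi_1a^*(k)+\chi_2b^*(k)$ is constant in time. When this constant is $1$, a computation gives
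\begin{equation}\label{req}
(i\partial_t+\lambda)r=h,\qquad\text{where}\quad r=\frac{\chi_2}{a^*(k)},\quad h=\frac{\gamma-k\beta}{a^*(k)^2}.
\end{equation}

\subsection{A bound for the transfer matrix}
Let $\mathcal T(k;t,t')$ be the propagator of \eqref{laxt} from time $t$ to time $t'$. It is entire in $k$, and $\mathcal T(k)^{-1}$ is the adjoint of $\mathcal T(-\bar k)$. In particular it is unitary for $k\in i\R$.

\begin{prop}\label{transfer}
There are $C,\Xi\ge1$, depending only on $\sup_t\|u(t)\|_{H^1}$, such that $\|\mathcal T(k;t,t')\|\le C$ for all $t\le t'$, $\sigma\ge0$ and $\xi\ge\Xi$.
\end{prop}

\begin{proof}
Take $t=0$, $\sigma>0$ and $\xi\ge1+2\|\beta\|_\infty$. Put $\ell(s)=-\log|\psi(k,s)|^2\ge0$.

Write a solution with $|\chi(0)|=1$ as $\chi=\zeta\psi+\chi^\perp$, with $\chi^\perp\perp\psi$. Since $|\det\mathcal T|=e^{-2\sigma\xi s}$, we have $|\chi^\perp|\le e^{-2\sigma\xi s}/|\psi|$. Since $\|V-V^\dagger\|\lesssim\sigma\xi$, we have $|\dot\zeta|\lesssim\sigma\xi|\chi^\perp|/|\psi|$. Hence
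\begin{equation}\label{Tb}
\log\|\mathcal T\|\le C+\sup_{s\ge0}\,(\ell(s)-\sigma\xi s).
\end{equation}
Next,
$$\partial_s|\psi|^2=-4\sigma\xi|b|^2+4\sigma\im(\beta a\bar b)\le\sigma\xi^{-1}|\beta|^2|\psi|^2 ,$$
so $\dot\ell\ge-\sigma\|\beta\|_\infty^2/\xi$. With $s_j=2^j/\sigma$, the right side of \eqref{Tb} is therefore at most
$$C+\ell(s_0)+\sum_{j\ge1}\big(\ell(s_j)-2^{j-2}\big)_+ .$$
By Lemma \ref{jost}(4), $\int\ell(s_j)\,d\xi\le2\pi M$. Also $(\ell-A)_+^{1/2}\le\ell A^{-1/2}$. Thus the integral of $(\log^+\|\mathcal T\|)^{1/2}$ over a unit interval in $\xi$ is bounded, uniformly in $\sigma$ and $t'$.

The function $\log^+\|\mathcal T\|$ vanishes on $i\R$, so its extension by zero to $\sigma<0$ is subharmonic. A nonnegative subharmonic function is bounded at the center of a unit disc by a multiple of its $L^{1/2}$ quasi-norm on the disc \cite[Theorem 9.20]{GT}. This proves the Proposition.
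\end{proof}

\section{A soliton far from the defect}

In this section $q\ne1$. Put
$$d=d(u)=\inf_{\theta,X}\big(\|u-e^{i\theta}S(\cdot+X)\|_{H^1}+e^{-X}\big).$$
We say that $u$ is \emph{far} if $d(u)\le d_0$, where $d_0=d_0(q)$ is small. The compactness of minimizing sequences for \eqref{nls} (\cite{CL}) gives the following fact.
\begin{enumerate}
\item[(F)] If $M(u_j)\to2$, $E(u_j)\to-2/3$ and $u_j(0)\to0$, then $d(u_j)\to0$, after reflecting some of the $u_j$.
\end{enumerate}

Let $u$ be far. By \eqref{solJ} and Lemma \ref{jost}(2), for $\sigma\ge1/4$ we have $\psi_\pm=(a_\pm^\infty,0)+O(d)$, where
$$a_+^\infty=1,\qquad a_-^\infty=\frac{k-1}{k+1}.$$
So $a_-$ has exactly one zero $p$ there, and
\begin{equation}\label{dec}
m_+=n_+,\qquad m_-=\frac c{k-p}+n_-,\qquad |p-1|+|c|+|n_\pm|\lesssim d,
\end{equation}
with $n_\pm$ holomorphic. We use $p$ and $c$ as the parameters of the soliton. For a large fixed $K$ let
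$$\mathcal E(u)=E+M-\tfrac43+K(M-2)^2 .$$

\begin{lema}\label{coer}
Let $u$ be far, $0\le v\le1$, $M(u)\le2+v$ and $\mathcal E(u)\le3v^2$. There are $\theta,X$ with $\|u-e^{i\theta}S(\cdot+X)\|_{H^1}+e^{-X}\lesssim d$ such that
$$d\lesssim e^{-X}+v+\|u_+\|,\qquad e^{-X\re p}\lesssim|c|,\qquad e^{-X}\lesssim|c|+v .$$
If $q<1$, the term $\|u_+\|$ can be omitted.
\end{lema}

\begin{proof}
Choose $\theta,X$ such that $\varepsilon=e^{-i\theta}u-S_X$, where $S_X=S(\cdot+X)$, is orthogonal to $iS_X$ and $S_X'$ for the real $L^2$ product. Up to an error $O(e^{-X}\|\varepsilon\|_{H^1}+e^{-2X}+\|\varepsilon\|^3_{H^1})$, $\mathcal E(u)$ equals
$$\|\varepsilon\|_{H^1}^2-\int S_X^2\big(6(\re\varepsilon)^2+2(\im\varepsilon)^2\big)+4K\Big(\int S_X\re\varepsilon\Big)^2-2q|\varepsilon(0)|^2 .$$
We localize with a quadratic partition of unity which varies on $[-2X/3,-X/3]$. The error is $O(X^{-1}\|\varepsilon\|_{H^1}^2)$. On the left piece the form is coercive in $H^1$ for $K$ large, by \cite{W}. On the right piece it is the form of $H+1$. This is coercive if $q<1$, and for any $q$ it becomes coercive after adding a multiple of $\|\varepsilon_+\|^2$. This gives the first bound.

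Since $a_-(p)=0$, Lemma \ref{jost} and \eqref{solJ} give
$$\tfrac12\le|\psi_-(X,p)|\le e^{X\re p}|b_-(p)|\lesssim e^{X\re p}|c| .$$
Finally $\re p\le1+v/2$ by Lemma \ref{jost}(4). The last bound follows on distinguishing $|c|\ge v^2$ and $|c|\le v^2$.
\end{proof}

Let now $u(t)$ be a solution which is far on a time interval. We insert \eqref{dec} in \eqref{ric} and separate the poles. This gives
\begin{gather}
\dot p=-icB_-(p),\qquad i\dot c=(1-p^2)c+g,\qquad g=c\big(\beta^*c-2\rho+2B_-(p)n_-(p)\big),\label{pc}\\
i\partial_tn_\pm=-\lambda n_\pm+k\beta+\gamma_\pm-2\rho n_\pm+B_\pm n_\pm^2+P_\pm,\label{neq}
\end{gather}
where $P_+=0$ and
$$P_-=-(k+p)c+2c\,\frac{B_-(k)n_-(k)-B_-(p)n_-(p)}{k-p}.$$
We put
$$\tilde d=d+|\gamma_+|+|\gamma_-|,\qquad \Gamma=\frac{2q}{1-q}.$$
The next lemma shows that the defect attracts the soliton if $\Gamma>0$ and repels it if $\Gamma<0$.

\begin{lema}\label{motion}
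There is a function $\nu(t)=O(d)$ such that
\begin{equation}\label{force}
\frac d{dt}(p+ic\bar\nu)=-i\Gamma|c|^2+O\big(|c|\,d\,(|p-1|+d\tilde d)\big).
\end{equation}
Suppose that $d\le D$, where $D(t)$ is small and its values on each unit interval are comparable. Then there are real functions $R=|c|(1+O(D^2))$ and $Y=-\im p+O(RD)$ such that
\begin{equation}\label{RY}
\dot R=R\,(2Y+O(D^2)),\qquad\dot Y=\Gamma R^2+O(RD^2).
\end{equation}
\end{lema}

\begin{proof}
Up to errors $O(d(|p-1|+d\tilde d))$, equation \eqref{neq} at $k=1$ reads
$$i\partial_tn_+(1)=\beta+\gamma_+,\qquad i\partial_tn_-(1)=\beta+\gamma_--2c .$$
Together with \eqref{vertex} this gives $\overline{B_-(p)}=\Gamma c+\dot\nu$, with the same error. Here $\nu$ is a fixed linear combination of $n_+(1)$ and $n_-(1)$. Since $\dot c=O(|c|(|p-1|+d\tilde d))$, we get \eqref{force}.

By \eqref{trace}, $\tilde d\lesssim D$ in the mean. So $\log|c|$ and $-\im(p+ic\bar\nu)$ satisfy the equations claimed for $\log R$ and $Y$, with errors $e(t)$ of the stated size in the mean. Extend $e$ by zero to earlier times, and subtract $\int_{t-1}^t(s-t+1)e(s)\,ds$ from the corresponding function. This replaces $e(t)$ by $\int_{t-1}^te$, and gives \eqref{RY}.
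\end{proof}

By \eqref{pc}, the values of $|c|$ on a unit interval are comparable. So when $q<1$, Lemma \ref{coer} allows us to take $D=C(|c|+v)$.

\begin{prop}\label{parab}
Let $q<1$, and let $U$ be a solution with $M\le2$ and $\mathcal E\le0$ which is far for all large negative $t$. Put $\alpha=(2\Gamma)^{-1/2}$. Then as $t\to-\infty$
$$|c|\sim\frac\alpha{|t|},\qquad\im p\sim\frac1{2t},\qquad d\lesssim\frac1{|t|},\qquad X=\log|t|+O(1).$$
In particular $M(U)=2$ and $E(U)=-2/3$.
\end{prop}

\begin{proof}
We use \eqref{RY} with $D=C|c|$. Then $\dot Y\asymp R^2$ and $|Y|\lesssim R$. Hence $R^2$ is integrable near $-\infty$, both $R$ and $Y$ tend to $0$, and $Y>0$. Since $1/R$ is Lipschitz,
$$Y(t)\gtrsim\int_{t-1/R(t)}^tR^2\gtrsim R(t).$$
So $\frac d{dt}R^2\sim\frac2\Gamma\frac d{dt}Y^2$. It follows that $\Gamma R^2\sim2Y^2$, that $\dot Y\sim2Y^2$, and that $Y\sim1/(2|t|)$. Finally $d\asymp e^{-X}\asymp|c|$ by Lemma \ref{coer}.
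\end{proof}

\section{The collision at zero speed radiates}

Throughout this section $0<q<1$.

\begin{defi}
A solution $U$ with $M=2$ and $E=-2/3$ is \emph{non-radiating} if for each sign there are solutions $u_j$ and times $t_j\to\pm\infty$ such that $u_j(\cdot,0)\to U(\cdot,0)$ in $H^1$ and $u_j(0,t_j)\to0$.
\end{defi}

This notion is invariant under translation and reversal of time.

\begin{teo}\label{rigid}
No non-radiating solution is far for all $t\le0$.
\end{teo}

In the rest of this section we suppose that $U$ is such a solution. All the scattering data refer to $U$.

\subsection{Continuation in the spectral parameter}

\begin{lema}\label{L1}
$U(t)\in L^1$ for all $t$, and $\|U(t)-e^{i\theta}S(\cdot+X)\|_{L^1}\lesssim|t|^{-1/3}$ as $t\to-\infty$.
\end{lema}

\begin{proof}
Let $\chi_L=\chi(x/L)$ vanish for $|x|\le L/2$ and equal $1$ for $|x|\ge L$. Then
$$\Big|\frac d{ds}\|\chi_LU\|\Big|\lesssim L^{-1}\|U_x\|_{L^2(|x|\ge L/2)}.$$
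For $-L\le s\le-1$ this is $O(1/(L|s|))$, by Proposition \ref{parab}. Integrating from $s=-L$ we get $\|\chi_LU(t)\|\lesssim L^{-1}\log L$ for $t\le-2$ and $L\ge|t|$. For any fixed $t$ the same bound holds with a constant depending on $t$. Summation over dyadic $L$ bounds the $L^1$ norm on $|x|\ge|t|$ by $C|t|^{-1/2}\log|t|$. On $|x|\le|t|$ we use the Cauchy--Schwarz inequality.
\end{proof}

\begin{lema}\label{cont}
On both sides $\psi(\cdot,t)$ extends holomorphically to $|\xi|>\Xi$. It is bounded there, uniformly in $t\in\R$. Moreover $|\xi\, b(i\xi,t)|\lesssim1/|t|$ for $|\xi|\ge\Xi+2$ and $t\le-1$.
\end{lema}

\begin{proof}
Take the sequence with $t_j\to+\infty$, with Jost solutions $\psi_j$ and transfer matrices $\mathcal T_j$. By (F) we may assume that $\psi_j(k,t_j)\to(a^\infty(k),0)$ for $\sigma>0$, where $a^\infty$ is one of $a_\pm^\infty$. The boundary values on $i\R$ converge weakly. Since $|\psi_j|\le1=|a^\infty|$ there, they converge in $L^2_{loc}$.

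Put
$$\chi_j(k)=\mathcal T_j(k;t,t_j)^{-1}(a^\infty(k),0).$$
By Proposition \ref{transfer} these functions are uniformly bounded for $\sigma\le0$, $\xi\ge\Xi$. By unitarity, $\chi_j-\psi_j(\cdot,t)\to0$ in $L^2_{loc}(i\R)$. Also $\psi_j(\cdot,t)\to\psi(\cdot,t)$ for $\sigma>0$. So a limit of the $\chi_j$ is a bounded holomorphic function with the same boundary values as $\psi(\cdot,t)$. It is the desired extension to $\xi>\Xi$. Time reversal gives the extension to $\xi<-\Xi$.

Equation \eqref{laxt} persists by analytic continuation. Let $\xi\ge\Xi_1=\Xi+1$. We solve its second row from $-\infty$ if $\sigma>0$, and from $+\infty$ if $\sigma<0$. This gives
$$|b(k,t)|\lesssim\int_\R e^{-2|\sigma|\xi|t-s|}\big(|k||\beta(s)|+|\gamma(s)|\big)ds .$$
In the mean, $\beta$ and $\gamma$ are bounded, and they are $O(1/|t|)$ for $s\le t/2$. Hence $(k-i\Xi_1)^2b/k=O(1/|t|)$ on the boundary of $\{\xi\ge\Xi_1,\ |\sigma|\le\xi\}$. By the Phragm\'en--Lindel\"of principle the same bound holds inside. The case $\xi<0$ is symmetric.
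\end{proof}

\subsection{Continuation to complex time}
Let $t$ be large and negative. By Lemmas \ref{jost}(3) and \ref{L1}, $|a_\pm|\ge1/2$ on $i\R$, and $p$ is the only zero of $a_+a_-$ in $\sigma\ge0$. The same lemmas show that $m$ and $km-\beta$ are $O(|t|^{-1/3})$ in $L^2(i\R)$. So $n_\pm$ is the Laplace transform of a function $y_\pm\in H^1(0,\infty)$. Using also Lemma \ref{cont},
\begin{equation}\label{apriori}
\|y_\pm\|_{H^1}+\sup_{\sigma\ge0}\,(1+|k|)|n_\pm|\lesssim|t|^{-1/3}.
\end{equation}

Put $\mathcal A_+=y_+$ and $\mathcal A_-=ce^{px}+y_-$, so that $\mathcal A_\pm(0)=\beta$. In view of \eqref{vertex}, the Riccati equation \eqref{ric} is the Laplace transform of
$$i\mathcal A_t=(H+1)\mathcal A+N,\qquad N_\pm=-2\rho\mathcal A_\pm+(\beta^*\partial_x-\gamma_\pm^*)(\mathcal A_\pm\star\mathcal A_\pm),$$
where $\star$ is convolution on $(0,x)$. We have $N_\pm(0)=-\rho\beta$. If $\mathcal A_\pm\in H^2_{loc}$, we also have $N_\pm'(0)=-\gamma^*_\pm\beta^2$. Thus $N$ is continuous at the origin and satisfies the jump condition \eqref{vertex}.

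The function $J$ given by
$$J_+=\frac p{p-q}e^{-px},\qquad J_-=e^{px}+\frac q{p-q}e^{-px}$$
solves $HJ=-p^2J$. Let $\tilde J$ be $J$ without the term $e^{px}$. We write $\mathcal A=cJ+w$, that is, $y=c\tilde J+w$. Then
\begin{equation}\label{weq}
iw_t=(H+1)w+f,\qquad f=N-gJ-c^2B_-(p)\partial_pJ,
\end{equation}
\begin{equation}\label{bg}
\beta=cJ(0)+w(0),\qquad\gamma_\pm=cJ_\pm'(0)+w_\pm'(0).
\end{equation}
The function $f$ satisfies the same conditions at the origin as $N$. The growing exponentials cancel in it:
$$f=-2\rho y+(\beta^*\partial_x-\gamma^*)(y\star y)-g\tilde J-c^2B_-(p)\partial_p\tilde J+f^0,$$
where $f^0_+=0$ and $f^0_-=2c\big(\beta^*y_--B_-(p)\int_x^\infty e^{p(x-x')}y_-(x')dx'\big)$.

Now $\partial_x(y\star y)$ is the convolution of $y$ with $y(0)\delta+y'$, whose Laplace transform is $kn$. So Plancherel's identity gives, for $\mathcal X=H^1$ or $\mathcal X=\D$,
\begin{equation}\label{fest}
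\|f\|_{\mathcal X}\lesssim\mathfrak b\,\Lambda\,(|c|+\|w\|_{\mathcal X}).
\end{equation}
Here $\mathfrak b$ is the sum of $|c|$, $|\beta|$, $|\gamma_\pm|$ and their starred versions. Likewise $\Lambda$ is the sum of $|c|$, $\|w\|_{\mathcal X}$, $\sup(1+|k|)|n_\pm|$ and their starred versions.

Equations \eqref{pc}, \eqref{weq}, \eqref{bg} and their conjugates, with $\rho=\beta\beta^*$, form a closed holomorphic system for $(c,p,w,c^*,p^*,w^*)$. We call it the \emph{reduced system}. Each of its solutions gives a solution $m_\pm$ of the first equation in \eqref{ric}. Define $z=(z_1,z_2,z_3,z_4)$ by
$$c=\frac\alpha te^{z_1},\quad c^*=\frac\alpha te^{z_2},\quad p=1+\frac i{2t}(1+z_3),\quad p^*=1-\frac i{2t}(1+z_4).$$
Let $[w]$ be the sum of $\|w\|_{\mathcal X}$, $|w_\pm'(0)|$ and their starred versions. By \eqref{bg}, $B_-(p)=\Gamma c^*+O(t^{-2}+[w])$. Hence, as long as $c$, $c^*$, $p-1$, $p^*-1$ and $\|w\|_{\mathcal X}$, $\|w^*\|_{\mathcal X}$ are $O(1/|t|)$, equations \eqref{pc} read
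\begin{equation}\label{zeq}
t\dot z_j=-z_{j+2}+e_j,\qquad t\dot z_{j+2}=1+z_{j+2}-e^{z_1+z_2}+e_{j+2},\qquad j=1,2,
\end{equation}
with $e_1,\dots,e_4=O(|t|^{-1}+|t|[w])$.

For small $z$ we write \eqref{zeq} as $t\dot z=Az+F$, where $A$ is the linear part. The eigenvalues of $A$ are $-1,0,1,2$, and the eigenvector for $-1$ is ${\bf1}=(1,1,1,1)$. Consider two arguments with $|z|\lesssim|t|^{-1/4}$, $[w]\lesssim|t|^{-5/4}$ and $\Lambda\lesssim|t|^{-1/3}$, and denote differences by $\Delta$. The same estimates give
\begin{equation}\label{lip}
|\Delta F|\lesssim|t|^{-1/4}|\Delta z|+|t|[\Delta w],\qquad\|\Delta f\|_{\mathcal X}\lesssim|t|^{-4/3}\big([\Delta w]+|t|^{-1}|\Delta z|\big).
\end{equation}
If $\mathcal X=H^1$, these bounds are understood in the mean. This is legitimate because the traces $w_\pm'(0)$ and their starred versions enter $F$ and $f$ linearly.

\begin{prop}\label{complex}
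Multiply $U$ by a suitable constant phase. For each $\vartheta\in(0,\pi/2)$ there is $T$ such that the data of $U$ extend to a holomorphic solution of the reduced system on the sector
$$\Sigma=\{t:\ |\arg(-T-t)|<\pi-\vartheta\}.$$
On $\Sigma$ we have $|z|\le|t|^{-1/4}$, $\|w\|_\D+\|w^*\|_\D\le|t|^{-13/10}$ and $\Lambda\lesssim|t|^{-3/4}$.
\end{prop}

\begin{proof}
We first work on the real axis, with $\mathcal X=H^1$. There $\mathfrak b\lesssim1/|t|$ in the mean. So \eqref{apriori}, \eqref{fest}, Duhamel's formula from $-\infty$ and Gronwall's inequality give $\|w\|_{H^1}\lesssim|t|^{-4/3}$. By \eqref{trace}, $[w]\lesssim|t|^{-4/3}$ in the mean. Thus the errors in \eqref{zeq} are $O(|t|^{-1/3})$.

By Proposition \ref{parab}, $(\re z_1,\re z_3)\to0$ and $\im z_3$ is bounded. In the time $\log|t|$, the origin is a saddle for $(\re z_1,\re z_3)$, with exponents $-1$ and $2$. So this pair is $O(|t|^{-1/3})$. The function $\im z_3$ has exponent $1$, so it is $O(|t|^{-1/3})$ as well. Then $\im z_1$ converges at the same rate, and we choose the phase so that the limit is $0$. Thus $z=O(|t|^{-1/3})$.

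Let $z^{(j)}$ be the component of $z$ for the eigenvalue $j$. For $t\le-T$ we obtain
\begin{gather*}
w(t)=-i\int_{-\infty}^0e^{is(H+1)}f(t+s)\,ds,\qquad
z^{(j)}(t)=\int_{-\infty}^0\frac{t^jF^{(j)}(t+s)}{(t+s)^{j+1}}ds\quad(j=0,1,2),\\
tz^{(-1)}(t)=-Tz^{(-1)}(-T)+\int_{-T}^tF^{(-1)}(s)\,ds,
\end{gather*}
and the conjugate equation for $w^*$.

We now keep the number $z^{(-1)}(-T)$ fixed and solve these equations for holomorphic functions on $\Sigma$, with $\mathcal X=\D$. On $\Sigma$ one has $|t|\gtrsim T+|t+T|$, and $|t+s|\gtrsim|t|+|s|$ for $s\le0$. Let $\varphi$ be smooth, zero near $0$ and equal to $|x|$ for $|x|\ge1$. We use the set defined by the stated bounds on $z,w,w^*$ and by
$$\|\varphi w\|_{H^1}+\|\varphi w^*\|_{H^1}\le|t|^{-1/4}.$$
It is complete for the distance $\sup|t|^{1/4}|\Delta z|+\sup|t|^{13/10}[\Delta w]$.

On this set $\|y\|_{W^{1,1}}\lesssim|t|^{-3/4}$ by interpolation. Therefore
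$$\Lambda\lesssim|t|^{-3/4},\quad\|f\|_\D\lesssim|t|^{-11/4},\quad\|\varphi f\|_{H^1}\lesssim|t|^{-2},\quad|F|\lesssim|t|^{-3/10}.$$
Commuting $\varphi$ with $H$ gives $\|\varphi e^{isH}f\|_{H^1}\lesssim\|\varphi f\|_{H^1}+|s|\|f\|_\D$. So for $T$ large the set is mapped into itself. By \eqref{lip} the map is a contraction, with constant $O(T^{-1/20})$. The same estimate on the real axis, with $\mathcal X=H^1$ and \eqref{trace}, shows that the fixed point coincides there with the data of $U$.
\end{proof}

The extensions for different $\vartheta$ agree, and we label them ``in''. The function $a_+$ also extends, by \eqref{ric}, and so does $a_-$:
\begin{equation}\label{aform}
a_+=\exp\Big(i\int_t^\infty(\rho-B_+n_+)\Big),\qquad a_-=\frac{k-p}{k+1}\exp\Big(i\int_t^\infty(\rho-\beta^*c-B_-n_-)\Big).
\end{equation}
The integrals go to infinity in $\Sigma$, and they tend to $0$ uniformly in $\sigma\ge0$. Put
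$$\beta_0=\frac\alpha{1-q},\qquad \tau_\pm=-q\mp(1-q).$$
By \eqref{bg}, as $t\to\infty$ in $\Sigma$,
\begin{equation}\label{lead}
t\beta\to\beta_0,\qquad t\gamma_\pm\to\tau_\pm\beta_0,\qquad tm_\pm\to\beta_0\frac{k+\tau_\pm}\lambda\quad(\sigma>1).
\end{equation}
The starred quantities have the same limits.

\subsection{The soliton has to return}
Fix a large negative $t_1$.

\begin{lema}\label{NR}
On both sides, for $\sigma>1$, $\xi<-\Xi$ and $\re\lambda<0$,
\begin{equation}\label{nr}
\int_{t_1}^{t_1+i\infty}e^{-i\lambda t}h\,dt=\int_{t_1}^{+\infty}e^{-i\lambda t}h\,dt .
\end{equation}
\end{lema}

\begin{proof}
For $\xi<-\Xi$ we can use \eqref{req} with $\chi=\psi(-k)$. Indeed, the constant there equals $|\psi|^2=1$ on $i\R$, and hence everywhere. Consider
$$e^{-i\lambda t_1}r(k,t_1)-i\int_{t_1}^{t_1+i\infty}e^{-i\lambda t}h\,dt .$$
This function is holomorphic for $\sigma>0$, $\xi<-\Xi$, $\re\lambda<0$, and continuous up to $i\R$. It vanishes on $i\R$, because there $r$ is bounded on the vertical ray by Proposition \ref{complex} and \eqref{aform}. So it vanishes identically.

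For $\sigma>1$, $r$ is bounded for real $t$, by Lemmas \ref{cont} and \ref{jost}(4). Since $\im\lambda<0$, we get $e^{-i\lambda t_1}r(k,t_1)=i\int_{t_1}^{+\infty}e^{-i\lambda t}h\,dt$.
\end{proof}

We want to use \eqref{nr} on the minus side near $k=1$, where $h$ may have a moving pole. We remove this pole as follows.

There is $r_0>0$ such that $d(U(t))\le d_0/2$ whenever $a_-(\cdot,t)$ has a zero within $3r_0$ of $1$. Indeed, suppose that such zeros tend to $1$ along a sequence of times. By \eqref{riesz}, $\|U_-\|^2\to2$ and $|a_-|\to|a_-^\infty|$. Since $|\psi|\le1$, every limit of $b_-$ has zero boundary values, so $b_-\to0$. Then $\beta\to0$ by Lemma \ref{jost}(1), and (F) applies.

Let $\eta(t)$ be a smooth function of $|p-1|$, equal to $1$ if $|p-1|\le2r_0$ and to $0$ if $|p-1|\ge3r_0$. Put $\eta=0$ if $U(t)$ is not far, and $\eta=1$ for large complex $t$. Define
$$G=\frac1{c^*\,\partial_ka_-^*(p^*)^2},\qquad\tilde h=h_--(i\partial_t+\lambda)\frac{\eta G}{k-p^*} .$$
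For a local choice of $\chi$ which is holomorphic in $k$, the residue of $r$ at $p^*$ is $G$, because $\chi_2b^*=1$ there. So by \eqref{req} $\tilde h$ has no pole when $\eta=1$. Since all the zeros have real part at most $1$ for real $t$, $\tilde h$ is holomorphic on
$$\mathcal K=\{\sigma>1\}\cup\{|k-1|<r_0\}.$$
When $\eta=1$, Cauchy's formula on $|k-1|=1/2$ gives
\begin{equation}\label{ht}
\tilde h=-(k+p^*)G+O(|\beta|+|\gamma_-|),\qquad|k-1|\le r_0 .
\end{equation}

At all real far times $|p-1|\lesssim d\lesssim|c|\asymp1/|G|$, by Lemma \ref{coer}. So $(p^*-1)G$ is bounded, and $G$ is bounded where $0<\eta<1$. By \eqref{pc} and \eqref{laxt}, $\dot G=O(1+|\gamma_-|)$. Consequently, for all real $t$, in the mean,
\begin{equation}\label{ht2}
\tilde h=-(k+1)\eta G+O(1)\quad(|k-1|\le r_0),\qquad\frac d{dt}(\eta G)=O(1).
\end{equation}
The difference $e^{-i\lambda t}(h_--\tilde h)$ is a time derivative. So \eqref{nr} holds with $\tilde h$ in place of $h$. By analytic continuation it then holds on the connected set $\{k\in\mathcal K:\re\lambda<0,\ \im\lambda<0\}$.

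\begin{prop}\label{return}
$U(t)$ is far for all large positive $t$, and $c^*\sim\alpha/t$ as $t\to+\infty$.
\end{prop}

\begin{proof}
By \eqref{ht2}, the functions $L^{-1}(\eta G)(Ls)$ converge locally uniformly on $s\ge0$ along subsequences $L\to\infty$. Let $G_\infty$ be a limit; it grows at most linearly. In \eqref{nr} take $\lambda=\zeta/L$, with $\zeta$ in the third quadrant, and divide by $L^2$. On the vertical ray $G\sim4t/\alpha$, by \eqref{aform}. So \eqref{ht} and \eqref{ht2} give
$$\int_0^\infty e^{-i\zeta s}G_\infty(s)\,ds=\int_0^{i\infty}e^{-i\zeta s}\frac{4s}\alpha\,ds=\int_0^\infty e^{-i\zeta s}\frac{4s}\alpha\,ds .$$
Hence $G_\infty=4s/\alpha$ for every subsequence, that is, $\eta G\sim4t/\alpha$. In particular $\eta=1$ for large $t$ and $d\to0$. Finally $c^*G\to4$.
\end{proof}

We can now apply Proposition \ref{complex} to $-\overline{U(x,-t)}$. By Proposition \ref{return} no change of phase is needed. So the data of $U$ near $t=+\infty$ extend to the sectors $-\Sigma$, with the same bounds on $z$ and $w$ and the same limits \eqref{lead}. We label this extension ``out''.

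Both extensions are defined for large $|t|$ in every closed subsector of the upper or the lower half-plane. From now on $\Delta$ means ``in'' minus ``out''. In \eqref{nr} we rotate the far part of the real axis upwards, and we shift both vertical rays to the imaginary axis. What remains are integrals over bounded paths. Thus, for $s_0$ large,
\begin{equation}\label{D0}
\begin{gathered}
\int_{is_0}^{i\infty}e^{-i\lambda t}\Delta h_+\,dt\quad\text{and}\quad\int_{is_0}^{i\infty}e^{-i\lambda t}\Delta\tilde h\,dt\\
\text{extend holomorphically to $\{\sigma>1\}$ and to $\mathcal K$, respectively.}
\end{gathered}
\end{equation}

\subsection{Comparison of the two continuations}

\begin{lema}\label{expo}
$|\Delta z|+[\Delta w]$ decays exponentially on the ray $t=is$, $s\to+\infty$.
\end{lema}

\begin{proof}
Take $\mathcal X=\D$, and put $\mathcal Z(s)=|\Delta z(is)|$, $W(s)=[\Delta w(is)]$. On the ray
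$$\partial_s\Delta w=(H+1)\Delta w+\Delta f,\qquad\partial_s\Delta w^*=-(H+1)\Delta w^*-\Delta f^* ,$$
and $H+1\ge\epsilon_0=1-q^2>0$. We solve the first equation from $\infty$ and the second from $s_0$. By \eqref{lip},
\begin{equation}\label{Wint}
W(s)\lesssim e^{-\epsilon_0(s-s_0)}W(s_0)+\int_{s_0}^\infty e^{-\epsilon_0|s-s'|}s'^{-4/3}\big(W+\mathcal Z/s'\big)ds' .
\end{equation}
So $\mathcal Z\lesssim s^{-j}$ implies $W\lesssim s^{-j-7/3}$ and $|\Delta F|\lesssim s^{-j-1/4}$. We integrate the components $0,1,2$ of $\Delta z$ from $\infty$, and the component $-1$ from $s_0$. Doing this for $j=\frac18,\frac38,\frac58,\frac78$ in turn, we find $t_0\in\mathbb C$ with
$$\Delta z=\frac{t_0}t{\bf1}+O(s^{-9/8}).$$

Replace the outgoing solution by its translate $t\mapsto t-t_0$. This adds $(t_0/t){\bf1}+O(|t|^{-5/4})$ to its $z$. For the new pair $\mathcal Z\lesssim s^{-9/8}$, so all four components can be integrated from $\infty$. The bounded function $\Theta=s\mathcal Z+s^{9/4}W$ then satisfies
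$$\Theta(s)\le C(s_0)e^{-\epsilon_0s/2}+C\int_s^\infty s'^{-5/4}\Theta\,ds'+C\int_{s_0}^\infty e^{-\epsilon_0|s-s'|/2}s'^{-1}\Theta\,ds' .$$
For $s_0$ large the integral operator has norm at most $1/2$ both on $L^\infty$ and on $e^{-\epsilon_0s/4}L^\infty$. So $\Theta$ decays exponentially.

It remains to prove that $t_0=0$. By \eqref{aform}, $G^{in}(t)-G^{out}(t-t_0)\to0$ on the ray. By Cauchy's estimates $\dot G^{out}\to4/\alpha$, so $\Delta G\to-4t_0/\alpha$. The product $(p^*-1)G$ has the same limit for both extensions. Hence \eqref{ht} gives $\Delta\tilde h\to4(k+1)t_0/\alpha$, uniformly for $k$ near $1$. If $t_0\neq0$, the second integral in \eqref{D0} is unbounded as $\lambda\uparrow0$. This contradicts \eqref{D0}.
\end{proof}

Let $\lambda_1\in(0,\infty]$ be the supremum of the numbers $\lambda'$ such that $\Delta\beta$, $\Delta\gamma_\pm$, $\Delta\beta^*$ and $\Delta\gamma_\pm^*$ are $O(e^{-\lambda's})$ at $t=is$. We say that a function has \emph{rate} $\lambda_1$ if it is $O(e^{-\lambda'\im t})$ for all $\lambda'<\lambda_1$, in every closed subsector of the upper half-plane, locally uniformly in $k$. The differences just listed are bounded in each such subsector. So they have rate $\lambda_1$, by the Phragm\'en--Lindel\"of principle.

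For $\sigma>1$ and $\re\lambda<0$ define, on both sides,
$$\Delta r=ie^{i\lambda t}\int_t^{i\infty}e^{-i\lambda s}\Delta h\,ds .$$
It solves $(i\partial_t+\lambda)\Delta r=\Delta h$. By \eqref{D0} it extends holomorphically to all of $\sigma>1$. Here and below $|t|$ is large, locally uniformly in $k$.

\begin{lema}\label{rate}
For $\sigma>1$, the functions $\Delta m$, $\Delta m^*$, $\Delta\log a$, $\Delta\log a^*$ and $\Delta r$ have rate $\lambda_1$. If $\lambda_1=\infty$, then on the plus side the first four have this rate for all $\sigma\ge0$.
\end{lema}

\begin{proof}
By \eqref{ric}, after multiplication by an integrating factor which tends to $1$, the function $\mathcal Y=\Delta m$ solves $(i\partial_t+\lambda)\mathcal Y=\mathcal S$, where $\mathcal S$ has rate $\lambda_1$. Since $\mathcal Y$ is bounded on the imaginary axis, for $\re\lambda<0$
\begin{equation}\label{ray}
\mathcal Y(k,t)=ie^{i\lambda t}\int_t^\infty e^{-i\lambda s}\mathcal S\,ds ,
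\end{equation}
where the path is vertical. By turning the path we continue the right side to all $k$ with $\lambda\notin[\lambda_1,\infty)$. These $k$ form a connected set, so \eqref{ray} persists.

Let $\epsilon>0$, and suppose first that $\lambda_1<\infty$. If $\im((\lambda-\lambda_1)t)<-\epsilon|t|$, we use \eqref{ray} along the ray through $t$. Otherwise we integrate the equation outwards along that ray, from a point of fixed modulus. In both cases $|\mathcal Y|\lesssim e^{-\lambda_1\im t+2\epsilon|t|}$. If $\lambda_1=\infty$, the vertical path in \eqref{ray} serves for all $k$.

The proof for $\Delta m^*$ is the same, with $-\lambda$ in place of $\lambda$. Then \eqref{ric} gives the claim for $\Delta\log a$ and $\Delta\log a^*$, and hence for $\Delta h$. Finally, the argument above applies to $\mathcal Y=\Delta r$.
\end{proof}

\begin{prop}\label{infty}
$\lambda_1=\infty$.
\end{prop}

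\begin{proof}
Suppose not. Let $\Omega\subset\{\sigma>1\}$ be a closed disc with center $k_1=\sqrt{1+\lambda_1}$. Consider, on both sides, the functions
\begin{equation}\label{list}
e^{-i\lambda_1t}\big(t^2\Delta\beta,\ t^2\Delta\gamma,\ t^2\Delta m,\ t^2\Delta r,\ \Delta\beta^*,\ \Delta\gamma^*,\ \Delta m^*,\ t\Delta\log a^*\big).
\end{equation}
Let $\mathcal N(t)$ be the maximum of their moduli over $k\in\Omega$. By Lemma \ref{rate}, $\log\mathcal N\le o(|t|)$ for $|\re t|\le\im t$. By the definition of $\lambda_1$, $\log\mathcal N(is_j)\ge-o(s_j)$ for some sequence $s_j\to\infty$.

Let $\epsilon_j\to0$ sufficiently slowly. Then the maximum of $\mathcal N(t)e^{-\epsilon_j|t-is_j|}$ over $|t-is_j|\le s_j/2$ is attained at a point $t_j$ with $|t_j-is_j|\le s_j/4$. Hence
$$\mathcal N(t_j+s)\le\mathcal N(t_j)e^{\epsilon_j|s|}\qquad\text{for }|s|\le s_j/4 .$$
Evaluate \eqref{list} at $t_j+s$ and divide by $\mathcal N(t_j)$. Along a subsequence the limits exist. They are bounded entire functions of $s$, so they do not depend on $s$. We denote them by
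$$(\hat\beta,\ \hat\gamma,\ \hat m,\ \hat r,\ \hat\beta^*,\ \hat\gamma^*,\ \hat m^*,\ \hat\ell\,).$$
They are holomorphic in $k$ inside $\Omega$. We pass to the limit in \eqref{ric}, its conjugate and \eqref{req}, using \eqref{lead}. With $m_0=\beta_0(k+\tau)/\lambda$ we obtain
\begin{equation}\label{limit}
\begin{aligned}
(\lambda-\lambda_1)\hat m&=k\hat\beta+\hat\gamma-2\beta_0\hat\beta^*m_0+(k\hat\beta^*-\hat\gamma^*)m_0^2,\\
(\lambda+\lambda_1)\hat m^*&=k\hat\beta^*+\hat\gamma^*,\\
\lambda_1\hat\ell&=\beta_0\hat\beta^*-\beta_0(k-\tau)\hat m^*,\\
(\lambda-\lambda_1)(a^\infty)^2\,\hat r&=\hat\gamma-k\hat\beta+2\beta_0(k-\tau)\hat\ell .
\end{aligned}
\end{equation}
At $k=k_1$ the left sides of the first and the last equation vanish. Solving for $\hat\beta$ and $\hat\gamma$ gives
\begin{align}
\lambda_1^2\beta_0^{-2}\hat\beta&=(\lambda_1-1-\tau_\pm^2)\hat\beta^*+2\tau_\pm\hat\gamma^*_\pm,\label{e1}\\
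\lambda_1^2\beta_0^{-2}\hat\gamma_\pm&=-2\tau_\pm\hat\beta^*+(\lambda_1+1+\tau_\pm^2)\hat\gamma_\pm^* .\label{e2}
\end{align}

By \eqref{vertex} we can write $\hat\gamma^*_\pm=-q\hat\beta^*\pm\varkappa$. Since $\tau_++\tau_-=-2q$, the difference of the two equations \eqref{e1} is $4q\varkappa=0$. So $\varkappa=0$, and then
$$\lambda_1^2\beta_0^{-2}(\hat\gamma_\pm+q\hat\beta)=-2(\tau_\pm+q)(1+q\tau_\pm)\hat\beta^* .$$
By \eqref{vertex} the sum of these two equations is $0=-4q(1-q)^2\hat\beta^*$. Hence $\hat\beta^*=\hat\gamma^*_\pm=0$, and therefore $\hat\beta=\hat\gamma_\pm=0$.

On the other hand, $\mathcal N(t_j)$ is attained at some $k^{(j)}\in\partial\Omega$. Along a subsequence $k^{(j)}\to k\ne k_1$. The limits taken along $k^{(j)}$ satisfy \eqref{limit}, and one of them has modulus $1$. But \eqref{limit} now forces all of them to vanish. This is a contradiction.
\end{proof}

\subsection{The monodromy around $t=\infty$}

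\begin{proof}[Proof of Theorem \ref{rigid}]
We work on the plus side. Both extensions satisfy $\beta^*(t)=\overline{\beta(\bar t)}$, and likewise for the other data. So the differences in Lemma \ref{rate} decay faster than any exponential on both halves of the imaginary axis.

Let $\Phi^{in}(k,t)$ and $\Phi^{out}(k,t)$ be the fundamental matrices of \eqref{laxt} for the two extensions, normalized at fixed base points. They are entire in $k$ and grow at most exponentially in $t$. Hence the limits
$$\mathcal C_\pm(k)=\lim_{s\to\infty}\big((\Phi^{out})^{-1}\Phi^{in}\big)(k,\pm is)$$
exist, are entire, and are approached faster than any exponential.

For $k\in i\R$, each extension has the fundamental matrix $\Psi$ with columns
$$(a(k),b(k))\qquad\text{and}\qquad e^{i\lambda t}(-b^*(-k),a^*(-k)).$$
By Lemma \ref{rate}, $(\Psi^{out})^{-1}\Psi^{in}\to I$ as $t\to\pm i\infty$. Therefore $\mathcal C_+=\mathcal C_-$ on $i\R$, and so for all $k$.

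Now take $k=-1$. Since $\tau_+=-1$, \eqref{lead} gives
$$V=\frac{V_0}t+o\Big(\frac1{|t|}\Big),\qquad V_0=\begin{pmatrix}0&0\\-2\beta_0&0\end{pmatrix}.$$
So the fundamental matrices and their inverses grow at most polynomially. Consider the propagators from $is$ to $-is$ along the left half circle, for ``in'', and along the right half circle, for ``out''. Since $\mathcal C_+=\mathcal C_-$, their difference tends to $0$ as $s\to\infty$. But they converge to $e^{\pi V_0}$ and $e^{-\pi V_0}$, whose difference is $2\pi V_0\ne0$. This contradiction proves the Theorem.
\end{proof}

\section{Capture and reflection of slow solitons for NLS-$\delta$}

\begin{proof}[Proof of Theorem \ref{nopass}]
Here $q<1$, and we may assume that $\mu$ is small. Suppose that the Theorem fails. Then there are solutions $u_j$ with $M(u_j)\to2$ and $E(u_j)\to-2/3$, and times $t_j^-<0<t_j^+$, such that
$$u_j(0,t_j^\pm)\to0,\qquad|u_j(0,0)|=\mu,\qquad|u_j(0,t)|\le\mu\ \text{ on }[t_j^-,0].$$
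By (F) and continuity, after a reflection $d(u_j(t))\le d_1$ on $[t_j^-,0]$. Here $d_1$ is as small as we wish if $\mu$ is small.

Along a subsequence, $u_j(t)\rightharpoonup U(t)$ for all $t$, where $U$ is a solution with $|U(0,0)|=\mu$. By (F), $u_j(t_j^\pm)\rightharpoonup0$. Since $U\ne0$, this forces $t_j^\pm\to\pm\infty$.

By Lemma \ref{coer} the center $X$ of $u_j(0)$ stays bounded, so $M(U)=2+O(d_1)$. For fixed $t\le0$ the center of $u_j(t)$ then stays bounded too, since otherwise $\|U(t)\|\lesssim d_1$. Hence $U(t)$ is far for all $t\le0$.

Put $\varepsilon_j=u_j(0)-U(0)$. Then $\varepsilon_j\rightharpoonup0$, $\|\varepsilon_j\|_{H^1}\lesssim d_1$ and $\|\varepsilon_j\|^2\to2-M(U)$. The Brezis--Lieb lemma gives
$$\mathcal E(U)=\lim\big(-\|\varepsilon_j\|^2_{H^1}+\|\varepsilon_j\|_{L^4}^4+K\|\varepsilon_j\|^4\big)\le-\tfrac12\limsup\|\varepsilon_j\|_{H^1}^2 .$$
So Proposition \ref{parab} applies, and it gives $\mathcal E(U)=0$. Therefore $\varepsilon_j\to0$ in $H^1$, and $U$ is non-radiating. This contradicts Theorem \ref{rigid}.
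\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We rescale $v$ as well. By \eqref{data}, \eqref{solJ} and Lemma \ref{jost}(2), at $t=0$
$$p=1-iv+O(v^2),\qquad c=O(v^2),\qquad M=2+O(v^2),\qquad\mathcal E\le3v^2 .$$

(1) Let $q<1$. Fix a small $\mu$, and suppose that $|u(0,t)|\le\mu$ for all $t\ge0$. By (F) the solution stays far, with $d$ small. So \eqref{RY} holds with $D=C(|c|+v)$.

Let $\epsilon_1=\frac18\min(1,\sqrt\Gamma)$. As long as $Y\ge\epsilon_1(R+v)$, we have
$$RY\le\dot R\le3RY,\qquad\dot Y\ge\tfrac12\Gamma R^2-C_0Rv^2 .$$
Then $Y^2-\frac18\Gamma R^2+2C_0Rv^2$ is nondecreasing. Since $R$ is small, this gives $Y^2\ge\frac12v^2+\frac18\Gamma R^2$, which improves the assumed bound. So that bound holds for all $t\ge0$, and $R$ grows exponentially. This is absurd.

Thus $|u(0,t_2)|>\mu$ for some $t_2>0$. For $v$ small Theorem \ref{nopass} applies with $t_1=0$, and we take $\kappa=\epsilon$.

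(2) Let $q>1$, so that $\Gamma<0$. Let $A_0$ be large, and then let $v$ be small. Consider an interval $[0,T]$ on which
\begin{equation}\label{boot}
d\le A_0v,\qquad\int_0^TR\,dt\le\frac{2\pi}{\sqrt{2|\Gamma|}} .
\end{equation}
We use \eqref{RY} with $D=A_0v$, and write $Y+i\sqrt{|\Gamma|/2}\,R=\varrho e^{i\phi}$ with $0<\phi<\pi$. Then $\frac d{dt}\varrho^2=O(RD^3)$, so $\varrho=v(1+O(A_0^3v))$. Moreover
$$\dot\phi=\sqrt{2|\Gamma|}\,R\,(1+O(A_0^3v)).$$
This improves the second bound in \eqref{boot}.

We also have $|c|+|\im p|\lesssim v$, with a constant independent of $A_0$. The real part of \eqref{force} gives first $|\re p-1|\lesssim A_0^2v^2$. Hence $|p-1|\lesssim v$, and a second use of \eqref{force} gives $|\re p-1|\lesssim A_0v^2$. By Lemma \ref{jost}(4),
$$\|u_+\|^2\le M-2\re p\lesssim A_0v^2 .$$
Now Lemma \ref{coer} gives $d\lesssim\sqrt{A_0}\,v$, which improves the first bound in \eqref{boot}.

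So \eqref{boot} holds with $T=\infty$. The function $R$ is integrable and Lipschitz, so $c\to0$. By Lemma \ref{coer}, $X(t)\to+\infty$. This completes the proof.
\end{proof}

\end{document}
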